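# Tree orders as a dividing line: covering graphs by pieces of bounded linear rankwidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under first-order transductions, linear orders generate the classes of bounded linear rankwidth, and tree orders generate the classes of bounded rankwidth. We show that this difference extends to a dividing line through all classes of graphs, strictly between monadic stability and monadic dependence.

1) A class does not transduce all tree orders if and only if each of its transductions has, for every $p$, $p$-covers of size $n^{o(1)}$ with bounded linear rankwidth. Equivalently, each of its transductions satisfies $\chi\le n^{o(1)}\omega$.

2) A hereditary class has such covers if and only if it is monadically dependent and avoids three explicit kinds of labelled lexicographic powers.

3) Low linear rankwidth covers of constant size are preserved by transductions, which answers a question of Nešetřil, Ossona de Mendez, Rabinovich and Siebertz. The analogous statement for rankwidth is false.

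## 1. Introduction

A dividing line sorts classes of structures by what can be defined in them. On one side a specific configuration can be defined, and on the other every structure decomposes into simple pieces. For graphs and first-order transductions, two such lines are well established. *Monadic stability* forbids linear orders, and *monadic dependence* (monadic NIP) forbids arbitrary graphs. This paper establishes a third one, which forbids tree orders.

The decompositions come from sparsity theory. Bounded expansion means having, for every $p$, a constant number of sets of bounded treedepth that cover all $p$-tuples of vertices. For hereditary classes, allowing $n^{o(1)}$ sets gives nowhere denseness [15]. With shrubdepth in place of treedepth, one obtains structurally bounded expansion [12] and monadic stability [2], respectively.

The first width measure that accommodates orders is linear rankwidth. After the introduction of low rankwidth colorings in [14], Nešetřil, Ossona de Mendez, Rabinovich and Siebertz [16] proposed to study classes with low linear rankwidth covers. They proved that bounded linear rankwidth implies linear $\chi$-boundedness, while lexicographic powers show that bounded rankwidth does not. We prove that, up to a factor $n^{o(1)}$, this contrast governs all classes of graphs.

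Call a class *ramified* if it transduces all finite tree orders. Say that it has *quasi-low linear rankwidth covers* if for every $p$ there is an $r$ such that its $n$-vertex graphs have $p$-covers of size $n^{o(1)}$ by sets of linear rankwidth at most $r$. Precise definitions are in Sections 2 and 3.

**Theorem 5.6.** *For every class $\mathscr C$ of graphs, the following are equivalent:*

1. *$\mathscr C$ is not ramified;*
2. *every transduction of $\mathscr C$ has quasi-low linear rankwidth covers;*
3. *in every transduction of $\mathscr C$, the graphs can be partitioned into $n^{o(1)}$ cographs;*
4. *every transduction of $\mathscr C$ satisfies $\chi\le n^{o(1)}\omega$;*
5. *in every transduction of $\mathscr C$, the graphs have a clique or a stable set of size $n^{1/2-o(1)}$;*
6. *there is $\delta>0$ such that, in every transduction of $\mathscr C$, all large enough graphs have a clique or a stable set of size $n^\delta$.*

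The factor $n^{o(1)}$ is needed, since nowhere dense classes can have large girth and unbounded chromatic number. We deduce the theorem from an exact description of the hereditary classes with these covers. It says that, within monadic NIP, the Ramsey obstruction of [16] is the only obstruction once labels are allowed.

**Theorem 5.5 (short form).** *A hereditary class has quasi-low linear rankwidth covers if and only if it is monadically NIP and every family of labelled lexicographic powers that it contains has bounded linear rankwidth.*

For covers of constant size we answer a question from the last section of [16].

**Theorem 6.2.** *Every transduction of a class with low linear rankwidth covers has low linear rankwidth covers.*

The closest earlier result is the theorem of Braunfeld, Nešetřil, Ossona de Mendez and Siebertz [2] on stable classes, which also gives the exponent $1/2$ for them. It is stated for colorings, and our results extend its cover form. Our argument is different, and its main external input is the almost linear neighborhood complexity of monadically NIP classes [8]. Trivially perfect graphs and their complements appear as obstructions to bounded linear cliquewidth in [3, 4]. A model-theoretic notion of treelessness is studied in [13].

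Section 3 describes the obstructions. Section 4 shows that a monadically NIP graph looks, on a large share of its $p$-tuples, like a lexicographic product of small factors. Section 5 shows that, without obstructions, only boundedly many factors are complicated, and that these can be discarded. Section 6 treats covers of constant size.

## 2. Classes, transductions and covers

### 2.1. Graphs and transductions

Graphs are finite and simple. We write $E(u,v)\in\{0,1\}$ for adjacency, with $E(u,u)=0$. Two disjoint sets $X,Y$ form a *homogeneous pair* if $E$ is constant on $X\times Y$. The symbol $n^{o(1)}$ denotes a function that is $O(n^\varepsilon)$ for every $\varepsilon>0$. It may depend on the class and on fixed parameters, but not on the graph.

A *transduction* adds finitely many arbitrary unary predicates, and then defines a subset of the domain and new relations on it by first-order formulas. Transductions compose. A class is *monadically NIP* if it does not transduce all graphs.

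The *linear rankwidth* $\operatorname{lrw}(G)$ is the least $r$ for which some vertex order has rank at most $r$, over $\mathbb F_2$, at each cut between a prefix and its complement. A class has bounded linear rankwidth if and only if it is a transduction of linear orders. It has bounded rankwidth if and only if it is a transduction of tree orders [6].

Let $F^{\bullet d}$ be the $d$-th lexicographic power of a graph $F$. We use three results of [16]:

* **(F1)** Graphs of linear rankwidth at most $r$ can be partitioned into $f(r)$ cographs.
* **(F2)** Closing a class under substitution increases its rankwidth by at most one.
* **(F3)** Every $d$-coloring of $F^{\bullet d}$ contains a monochromatic induced copy of $F$.

A ramified class transduces every class of bounded rankwidth, in particular the powers of $P_4$. By (F1) and (F3), it therefore has unbounded linear rankwidth. Thus half-graphs are unstable but not ramified, while cographs are monadically NIP and ramified.

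### 2.2. Covers and ordered models

A *$p$-cover* of a structure is a family of sets such that any $p$ or fewer elements lie in one of them. A class has *low linear rankwidth covers* if, for every $p$, its graphs have $p$-covers of bounded size by sets inducing bounded linear rankwidth. *Quasi-low* covers have size $n^{o(1)}$ instead, with the width still bounded in terms of $p$. Low rankwidth covers are defined likewise.

We identify a node of a rooted tree with the set of leaves below it. An *ordered model* of $G$ with $p$ labels consists of:

* a rooted tree with leaf set $V(G)$, and a labelling $\lambda:V(G)\to[p]$;
* for each inner node $x$, a linear order on its children and a map $M_x:[p]^2\to\{0,1\}$.

We require $E(u,v)=M_x(\lambda(u),\lambda(v))$ whenever $u\in y$, $v\in y'$ and $y<y'$ are children of $x$. These are essentially the embedded shrubdepth decompositions of [17]. Ordered models restrict to induced subgraphs. With one label, they are cotrees.

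**Lemma 2.1.** *If $G$ has an ordered model of height $h$ with $p$ labels, then $\operatorname{lrw}(G)\le ph$.*

*Proof.* Order the leaves from left to right, and cut just before a vertex $v$. The neighborhood of an earlier vertex $u$ in the suffix depends only on $\lambda(u)$ and on the least common ancestor of $u$ and $v$. ∎

### 2.3. Monadically NIP classes

**Theorem 2.2** ([8, Theorem 2 and Corollary 3]; the second item rests on [19]). *Let $\mathscr C$ be monadically NIP, and let $G\in\mathscr C$ have at most $n$ vertices. Then:*

* *for every nonempty $A\subseteq V(G)$, there are at most $n^{o(1)}|A|$ distinct sets $N(v)\cap A$;*
* *$V(G)$ has a linear order in which every neighborhood is a union of $n^{o(1)}$ intervals.*

**Theorem 2.3** ([10]). *Let $\mathscr C$ be hereditary and not monadically NIP. Then $\mathscr C$ contains graphs $G_1,G_2,\dots$, forming a class that is not monadically NIP, with the following property for some $q$. The set $V(G_t)$ is a union of sets $C_{ij}$ $(i,j\in[t])$ of size at most $q$. For all $A,B\subseteq[t]$ of equal size $t'$, the union of the $C_{ij}$ over $A\times B$ induces $G_{t'}$.*

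This is the part we need of the forbidden induced subgraph characterization in [10]. The $G_t$ are the comparability grids, or the flipped crossings of one fixed kind. In the latter case $C_{ij}$ consists of two roots and the path assigned to them.

## 3. Lexicographic powers

### 3.1. Templates and seeds

Let $I$ be a finite set of labels. A *template* $\theta$ over $I$ has a set $D$ of at least two points. For distinct $a,b\in D$ it has a map $\theta_{ab}:I^2\to\{0,1\}$, with $\theta_{ba}(j,i)=\theta_{ab}(i,j)$.

For a nonempty $I$-labelled graph $Z$, the labelled graph $\theta\bullet Z$ consists of one copy of $Z$ for each point of $D$. A vertex labelled $i$ in copy $a$ and a vertex labelled $j$ in copy $b\ne a$ have adjacency $\theta_{ab}(i,j)$. The product of two templates is defined lexicographically, so that $(\theta\bullet\theta')\bullet Z=\theta\bullet(\theta'\bullet Z)$.

We call $(\theta,Z)$ a *seed*, and the graphs $\theta^d\bullet Z$ its *powers*. These are the labelled lexicographic powers of the introduction. Their copies of $Z$ are indexed by the words of $D^d$. The adjacency between two copies is decided by the first letters at which their words differ.

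The *$(i,j)$-weight* of a pair $\{a,b\}$ is $\theta_{ab}(i,j)+\theta_{ba}(i,j)$. It is symmetric in $i$ and $j$, and it is even if $i=j$. If all pairs have $(i,j)$-weight $1$, the rule "$a\to b$ when $\theta_{ab}(i,j)=1$" defines the *$(i,j)$-tournament* on $D$.

Let $w:I^2\to\{0,1,2\}$ be symmetric. Two distinct vertices $u,v$ are *$w$-anomalous* if $w(\lambda(u),\lambda(v))$ is even and differs from $2E(u,v)$. An *anomalous path* is a path, possibly of one vertex, in the graph of these pairs.

### 3.2. Wild seeds

A seed $(\theta,Z)$ is *wild* in each of the following cases.

* **(a)** Labels $i,j$ occur in $Z$, and two pairs of points have different $(i,j)$-weights.
* **(b)** Labels $i,j$ occur in $Z$, all pairs have $(i,j)$-weight $1$, and the $(i,j)$-tournament is not transitive.
* **(c)** All pairs of points have the same weights, given by a function $w$, and there are labels with $w(i,j)=w(i',j')=1$ such that:
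  * the two corresponding tournaments are linear orders that are neither equal nor opposite;
  * $j$ and $j'$ occur in $Z$;
  * $Z$ has a $w$-anomalous path from a vertex labelled $i$ to a vertex labelled $i'$.

**Lemma 3.1.** *The powers of a wild seed form a ramified class.*

*Proof.* It suffices to define, for every $d$, the relation "$\tau$ is a prefix of $\sigma$" between binary words $\tau$ of length less than $d$ and binary words $\sigma$ of length $d$. Inclusion of neighborhoods then gives the order of a complete binary tree, and every finite tree order embeds in such an order.

We represent each $\tau$ by a *marker word* over $D$, and each $\sigma$ by a *leaf word*. Marker words are padded arbitrarily to the length of the leaf words. Unary predicates record which copies are markers or leaves, and which vertex of $Z$ each vertex is a copy of. Write $\alpha_z$ for the copy of $z$ indexed by the word $\alpha$. Fix vertices $z,y$ of $Z$ labelled $i,j$.

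(a) One of the two weights is even, say $\theta_{ab}(i,j)=\theta_{ba}(i,j)=\epsilon$. The other pair can be named so that $\theta_{a'b'}(i,j)=1-\epsilon$. For a word $\sigma=\sigma_1\cdots\sigma_t$ over $\{a,b\}$, put $\hat\sigma=b'\sigma_1\cdots b'\sigma_t$. Take the leaf words $\hat\sigma$ and the marker words $\mu=\hat\tau a'$.

If $\tau$ is a prefix of $\sigma$, these words first differ in the letters $a',b'$. Otherwise they first differ in the letters $a,b$. So $E(\mu_z,\hat\sigma_y)=1-\epsilon$ exactly when $\tau$ is a prefix of $\sigma$.

(b) Take a directed triangle $a\to b\to c\to a$. Use the leaf words $\sigma\in\{a,b\}^d$ and the marker words $\mu=\tau c$. The vertices $\sigma_z$ and $\sigma_y$ form a half-graph, so the lexicographic order of the vertices $\sigma_y$ is definable.

Along this order, $E(\mu_z,\sigma_y)$ is $0$ before the extensions of $\tau$, then $1$ on those of $\tau a$, then $0$ on those of $\tau b$, and $1$ afterwards. Hence $\sigma$ extends $\tau$ exactly when it belongs to a pair $\sigma'<\sigma''$ with values $1$ and $0$, respectively.

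(c) Let $z,z'$ be the ends of the anomalous path, and let $y'$ be labelled $j'$. Anomalous pairs never join different copies, so following the path defines the matching $\alpha_z\leftrightarrow\alpha_{z'}$. The vertices $\alpha_z$ and $\alpha_y$ form a half-graph, in which the matching $\alpha_z\leftrightarrow\alpha_y$ is definable by inclusion of neighborhoods. The same holds for $z',y'$.

We can therefore define whether the two lexicographic orders agree on a given pair of words. Choose a pair $a,b$ on which the two tournaments agree and a pair $a',b'$ on which they disagree. With the words of case (a), the orders disagree on $\mu,\hat\sigma$ exactly when $\tau$ is a prefix of $\sigma$. ∎

### 3.3. A density Ramsey property

The next lemma is a density version of (F3), proved like the Sauer–Shelah lemma.

**Lemma 3.2.** *Let $(\theta,Z)$ be a seed with $m$ points, and let $A\subseteq D^d$. If $|A|>(d+1)^e(m-1)^d$, then the copies of $Z$ indexed by $A$ contain $\theta^e\bullet Z$ as an induced subgraph.*

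*Proof.* Let $g(d,e)$ be the largest size of a set that fails to contain this labelled graph. Then $g(d,0)=0$ and $g(0,e)\le1$. Split such a set by first letters. No part contains $\theta^e\bullet Z$, and at least one part does not contain $\theta^{e-1}\bullet Z$. Thus
$$g(d,e)\le(m-1)g(d-1,e)+g(d-1,e-1),$$
and the bound follows by induction. ∎

## 4. Block trees in monadically NIP classes

In this section $\mathscr C$ is hereditary and monadically NIP.

### 4.1. Local partitions

The following lemma is related to flip-separability [1] and to the Damping Theorem of [9]. Since we may discard a set of small measure, it has a short direct proof. Welzl orders were used in a similar way in [7].

**Lemma 4.1.** *For all $r\ge1$ and $\eta>0$ there is $k=n^{o(1)}$ with the following property. Let $G\in\mathscr C$ have at most $n$ vertices, let $s$ be an integer with $2\le s\le n$, and let $\nu$ be a probability measure on $V(G)$. Then there are a set $W$ with $\nu(W)\ge1-\eta$, a graph $H$ on $W$, and a partition of $W$ into at most $ks$ cells of size at most $\lceil |G|/s\rceil$, such that:*

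1. *every ball of radius $r$ in $H$ meets at most $k$ cells;*
2. *if $X,Y$ are disjoint, each lies in one cell, and no edge of $H$ joins them, then they form a homogeneous pair in $G$.*

*Proof.* Let $j_0$ be least with $2^{j_0}\ge2r$, and put $\eta'=\eta/(j_0+2)$.

*The graph $H_0$.* Let $S$ consist of all vertices of measure at least $1/s$ and of $\lceil2s\ln n\rceil$ independent samples from $\nu$. By a union bound, we may assume that
$$N(u)\cap S=N(u')\cap S\quad\Longrightarrow\quad\nu\bigl(N(u)\triangle N(u')\bigr)\le1/s .$$
Partition $V(G)\setminus S$ into *classes* by neighborhood in $S$. By Theorem 2.2 there are at most $n^{o(1)}s$ classes. Fix a representative of each class, and write $u^*$ for that of the class of $u$.

Join distinct $u,v\notin S$ in $H_0$ if $E(u,v)\ne E(u^*,v)$ or $E(u,v)\ne E(u,v^*)$. The vertices of $S$ are isolated in $H_0$. This graph is obtained from $G$ by a fixed transduction.

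Suppose that $X,Y$ are disjoint subsets of classes, with no $H_0$-edge between them. Then $E(u,v)$ on $X\times Y$ depends neither on $u$ nor on $v$. Also, each vertex of $S$ forms a homogeneous pair with each class. So item 2 will hold, provided every cell is a subset of a class or a singleton of $S$.

*Making balls light.* We construct sets $V(G)\setminus S\supseteq W_0\supseteq\dots\supseteq W_{j_0}$, losing measure at most $\eta'$ at each step. All balls of radius $2^j$ in $H_0[W_j]$ will have measure at most $k_j/s$, where $k_j=n^{o(1)}$.

We have $\sum_{u\notin S}\nu(u)\,\nu(N_{H_0}[u])\le3/s$. So Markov's inequality gives $W_0$, with $k_0=3/\eta'$.

Given $W_j$, consider the balls of radius $2^j$ in $H_0[W_j]$. They are the closed neighborhoods of a graph obtained by a fixed transduction. Hence they have at most $k's$ traces on any set of at most $s$ vertices, where $k'=n^{o(1)}$.

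Sample $x_1,\dots,x_s$ independently from $\nu$, and put $a=\lceil6k_j+\log_2(ns)\rceil$. A given ball contains $a$ or more terms of this sequence with probability at most $\binom sa(k_j/s)^a\le2^{-a}$. So with probability at least $1-1/s$, no ball does.

Let $q$ be the probability that two independent samples lie in a common ball. Counting ordered pairs of indices in expectation gives
$$q\,s(s-1)\le k's\,a^2+s,$$
so $q\le n^{o(1)}/s$. Two vertices at distance at most $2^{j+1}$ lie in a common ball. Markov's inequality therefore gives $W_{j+1}$.

*The cells.* Put $W'=W_{j_0}$, and let $R$ contain one vertex of $W'$ from each class meeting $W'$. Define a graph on $W'$ as follows. Each vertex of $R$ is adjacent to the other vertices of its class. Two vertices outside $R$ are adjacent if their distance in $H_0[W']$ is at most $2r$.

Apply Theorem 2.2 to this transduction of $G$. We obtain an order on $W'\setminus R$ in which every class, and every ball of radius $2r$ centered outside $R$, occupies at most $k''=n^{o(1)}$ intervals.

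Cut this order wherever the class changes, and also after every $\lceil|G|/s\rceil$ vertices. The resulting intervals and the singletons of $R\cup S$ are the cells. Their number $K$ is at most $n^{o(1)}s$. Discard the cells of measure less than $\eta'/K$. Let $W$ be the union of the others, and let $H=H_0[W]$. Then $\nu(W)\ge1-\eta$.

It remains to check item 1 for a ball $B$ centered outside $S$. If $B\subseteq R$, put $B'=B$. Otherwise let $B'\supseteq B$ be the ball of radius $2r$ in $H_0[W']$ around a vertex of $B\setminus R$. In both cases $B'$ meets at most $2k''$ cells without containing them. It contains at most $(k_{j_0}/s)(K/\eta')=n^{o(1)}$ undiscarded cells. ∎

### 4.2. Separating a set of tuples

The next lemma adapts random-order partitioning, as in [5].

**Lemma 4.2.** *Let $H$ be a graph labelled by $\lambda:V(H)\to[p]$ and partitioned into cells, such that every ball of radius $p^2+1$ meets at most $k$ cells. Let $T$ be a set of tuples $(v_1,\dots,v_p)$ with $\lambda(v_i)=i$. Then some set $U$ contains at least $|T|/\bigl((p^2+1)(pk)^{p^2}\bigr)$ of these tuples and carries a map $\kappa$ to $p$-tuples of cells, such that:*

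* *$\kappa$ is constant along the edges of $H[U]$;*
* *every $v\in U$ lies in the cell $\kappa(v)_{\lambda(v)}$;*
* *all cells of $\kappa(v)$ meet the component of $v$ in $H$.*

*Proof.* Choose $\rho\in\{0,\dots,p^2\}$ and linear orders $\pi_1,\dots,\pi_p$ of the cells, uniformly and independently. Let $c^i_t(v)$ be the $\pi_i$-first cell within distance $t$ of $v$. Put $v$ in $U$ if $c^i_\rho(v)=c^i_{\rho+1}(v)$ for all $i$, and $v\in c^{\lambda(v)}_\rho(v)$. Set $\kappa(v)=(c^i_\rho(v))_{i\in[p]}$.

For adjacent $u,v\in U$ we have $c^i_\rho(v)=c^i_{\rho+1}(v)\le c^i_\rho(u)$ in $\pi_i$, and symmetrically. So $\kappa(u)=\kappa(v)$.

Fix a tuple of $T$, and let $Q_i$ be the cell of $v_i$. For at least one value of $\rho$, none of the distances $\operatorname{dist}(v_j,Q_i)$ equals $\rho+1$. At most $pk$ cells are within distance $p^2+1$ of the tuple. With probability at least $(pk)^{-p^2}$, every $\pi_i$ lists these cells starting with $Q_i$, followed by the other cells among $Q_1,\dots,Q_p$.

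If both events occur, each $c^i_{\rho+1}(v_j)$ is one of $Q_1,\dots,Q_p$. It is then within distance $\rho$ of $v_j$, and it equals $Q_j$ when $i=j$. So the tuple lies in $U$. Taking expectations proves the lemma. ∎

A *block tree* of a labelled graph is a rooted tree whose leaves are the vertices, all at the same depth, with the following property. For distinct siblings $x,y$ and labels $i,j$, the vertices labelled $i$ in $x$ and those labelled $j$ in $y$ form a homogeneous pair.

From now on, whenever we shrink a set $T$ of tuples, we delete the vertices that lie in no remaining tuple, and the nodes that become empty.

**Proposition 4.3.** *Fix $p\ge1$ and $L\ge2$. Let $G\in\mathscr C$ have $n$ vertices, with $n$ large, and let $T$ be a nonempty set of $p$-tuples of distinct vertices. After shrinking $T$ by a factor of at most $n^{o(1)}$:*

* *every vertex occurs in only one position, which we call its label;*
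* *the remaining graph has a block tree of depth $L+1$ in which every node has at most $n^{2p/L}$ children.*

*Proof.* A random labelling gives the first item at the cost of a factor $p^p$. Put $s=2p\lceil n^{1/L}\rceil$. We build the tree from the root, one level at a time.

For each node $x$ of the current level, give each $v\in x$ a measure proportional to the number of tuples containing it. Apply Lemma 4.1 to $G[x]$, with $r=p^2+1$ and $\eta=1/(2p)$. At most $\eta p|T|=|T|/2$ tuples contain a discarded vertex. Apply Lemma 4.2 to the other tuples, in the disjoint union of the graphs $H$.

The children of $x$ are the nonempty fibers of $\kappa$ inside $x$. No $H$-edge joins two of them, and the vertices of one label in a child lie in one cell. So the required pairs are homogeneous. There are at most $(ks)^p\le n^{2p/L}$ children, each of size at most
$$p\lceil|x|/s\rceil\le\max\bigl(p,\ |x|\,n^{-1/L}\bigr).$$
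After $L$ steps all nodes have size at most $p$, and we add a level of singletons. Each step costs a factor $n^{o(1)}$. ∎

## 5. From block trees to linear rankwidth

Sections 5.1–5.3 prove the following statement.

**Proposition 5.1.** *Let $\mathscr C$ be hereditary and monadically NIP. Suppose that no wild seed with at most $p$ labels has all its powers in $\mathscr C$. Then there is $h$ with the following property. For every $\varepsilon>0$, every large enough $n$-vertex graph $G\in\mathscr C$ and every set $T$ of $p$-tuples of distinct vertices, some set containing at least $n^{-\varepsilon}|T|$ of these tuples has an ordered model of height at most $h$ with $p$ labels.*

We first fix the constants. A *$b$-witness* is a triple $(\theta,\theta',Z)$ over a subset of $[p]$ such that $\theta$ and $\theta'$ have two or three points, $|Z|\le b$, and $(\theta\bullet\theta',Z)$ is wild. Up to isomorphism there are finitely many $b$-witnesses, say $t(b)\ge1$. By hypothesis, there is $e(b)\ge1$ such that $(\theta\bullet\theta')^{e(b)}\bullet Z\notin\mathscr C$ for all of them. Put
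$$N_1=2e(2)t(2),\qquad b=(6p^2+1)^{2pN_1}+2,\qquad N_2=2e(b)t(b),$$
$$N=2p(N_1+N_2+1),\qquad h=3N.$$
None of these depends on $\varepsilon$. Now choose $L\ge\max(2,\,4p^2N/\varepsilon)$ and apply Proposition 4.3.

### 5.1. Regularizing the tree

The steps of this subsection shrink $T$ by a factor independent of $n$. They are in the spirit of Füredi's homogeneous subfamily lemma [11].

At each depth $\ell$, a tuple determines a partition of $[p]$ by grouping the positions that lie in the same node. By pigeonhole, we may assume that this partition $\Pi_\ell$ is the same for all tuples. A *slot* is a pair $(\ell,I)$ with $I\in\Pi_\ell$. The slots form a tree with $p$ leaves.

Assign to each node of depth $\ell$ a random part of $\Pi_\ell$. Keep a tuple if every node that it meets is assigned exactly the set of its positions in that node. This happens with probability at least $p^{-p(L+2)}$. We may thus assume that every node belongs to one slot $(\ell,I)$, and that its set of labels is exactly $I$. Every tuple has one node in each slot.

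A slot with several child slots is *splitting*. The other non-leaf slots with a common set $I$ form a *chain*. There are fewer than $2p$ chains and fewer than $p$ splitting slots. A root-to-leaf path of slots meets at most $p$ chains.

We consider two kinds of configurations.

* A template with two or three points *occurs* in a slot of a chain if it describes the adjacencies between some children of one node of that slot.
* A labelled graph with at most $b$ vertices *occurs* in a slot if it is an induced labelled subgraph of one node of that slot.

Shrinking $T$ creates no new occurrence. Put $\gamma=1/(L+3)$. Suppose that passing to some subset of density at least $\gamma$ in $T$ makes a configuration cease to occur in some slot. Then we pass to that subset, and repeat. The number of rounds is bounded in terms of $p$, $b$ and $L$. Until the end of Section 5.3, occurrence refers to the resulting set $T$.

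**Lemma 5.2.** *Let $\sigma_1,\dots,\sigma_{d+1}$ be slots with the same set of labels and strictly increasing depths. Suppose that $\theta_t$ occurs in $\sigma_t$ for $t\le d$, and that $Z$ occurs in $\sigma_{d+1}$. Then $\theta_1\bullet\dots\bullet\theta_d\bullet Z$ is an induced subgraph of $G$.*

*Proof.* Put $Z_{d+1}=Z$ and $Z_t=\theta_t\bullet Z_{t+1}$. Let $A_t$ be the set of tuples whose node in $\sigma_t$ contains $Z_t$ as an induced labelled subgraph.

Passing to $T\setminus A_{d+1}$ removes all occurrences of $Z$ in $\sigma_{d+1}$. So this set has density less than $\gamma$.

Passing to $A_{t+1}\setminus A_t$ removes all occurrences of $\theta_t$ in $\sigma_t$. Indeed, suppose that one remained at a node $x$. Each child involved carries a tuple of $A_{t+1}$, and so it contained $Z_{t+1}$ before the shrinking. Then $x$ contained $Z_t$, although it carries a tuple outside $A_t$. So this set also has density less than $\gamma$.

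As $(d+1)\gamma<1$, the set $A_1$ is nonempty. ∎

### 5.2. Cutting the chains

Let $J$ be an interval of a chain with label set $I$, and let $J^+$ be the slot just below it.

Call $J$ *uniform* if two conditions hold:

* all two-point templates occurring in $J$ have the same weights $w_J$ (put $w_J=0$ if there are none);
* no three-point template occurring in $J$ is a directed triangle for a pair $(i,j)$ with $w_J(i,j)=1$.

Call a uniform interval *coherent* if the following also holds. Suppose that $w_J(i,j)=w_J(i',j')=1$. Suppose that some graph occurring in $J^+$ contains the labels $j,j'$ and a $w_J$-anomalous path from label $i$ to label $i'$. Then $\theta_{12}(i,j)+\theta_{12}(i',j')$ has the same parity for all two-point templates $\theta$ occurring in $J$.

If $J$ is not uniform, there is a $2$-witness of type (a) or (b) whose templates occur in $J$ and whose graph occurs in $J^+$. For type (b), take both templates to be the triangle. If $J$ is uniform but not coherent, there is such a $b$-witness of type (c).

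Suppose that $2e$ disjoint intervals of one chain share a witness $(\theta,\theta',Z)$. Take $\theta$ and $\theta'$ from them alternately, and $Z$ from just below the last one. By Lemma 5.2, $G$ contains $(\theta\bullet\theta')^e\bullet Z$. Hence a chain has fewer than $N_1$ disjoint non-uniform intervals. Likewise it has fewer than $N_2$ disjoint intervals that are uniform but not coherent.

Scan each chain downwards, extending the current interval while it remains uniform. When the next slot would destroy uniformity, declare that slot *exceptional* and start again below it. This leaves at most $N_1$ uniform intervals, called *long segments*, and fewer than $N_1$ exceptional slots.

Scan the long segments in the same way with respect to coherence. This declares fewer than $N_2$ further slots exceptional and leaves at most $N_1+N_2$ coherent intervals, called *short segments*. Finally, declare all splitting slots exceptional. In total there are at most $N$ exceptional slots and at most $N$ short segments.

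For each node of an exceptional slot and each child slot, keep just one child, chosen at random. A tuple survives with probability at least $n^{-2p^2N/L}\ge n^{-\varepsilon/2}$. Fix an outcome in which at least this proportion survives. For large $n$, at least a proportion $n^{-\varepsilon}$ of the original tuples remains.

It remains to find an ordered model of the surviving graph. Note that the children of a node in an exceptional slot now have disjoint label sets. So the adjacency between different children of such a node depends only on labels.

### 5.3. Building the ordered model

**Lemma 5.3.** *Let $J$ be uniform, let $x$ be a node of its top slot, and let $Y$ be the set of nodes of $J^+$ below $x$. Consider vertices labelled $i$ and $j$ in distinct nodes $y,y'\in Y$.*

* *If $w_J(i,j)$ is even, their adjacency is $w_J(i,j)/2$.*
* *If $w_J(i,j)=1$, they are adjacent exactly when $y<_{ij}y'$, for a linear order $<_{ij}$ on $Y$.*

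*Proof.* The adjacency is given by a template at the least common ancestor of $y$ and $y'$. This settles the even case. In the odd case, the children of each node form a tournament without directed triangles, that is, a linear order. Let $<_{ij}$ be the resulting lexicographic order. ∎

**Lemma 5.4.** *For every symmetric $w:[p]^2\to\{0,1,2\}$, every induced path in the graph of $w$-anomalous pairs has at most $b-2$ vertices.*

*Proof.* Contract each long segment to one level. The resulting tree has height at most $2pN_1$. At each of its nodes, and for each pair of labels, the adjacency between different children is either constant or given by a linear order of the children. The anomalous graph has the same property, since on each pair of labels it is $G$, the complement of $G$, or empty.

Consider an induced path inside a node. We claim that at most $6p^2$ of its edges join different children. Otherwise, taking every third such edge gives an induced matching with more than $2p^2$ edges. Three of them, $u_1v_1,u_2v_2,u_3v_3$, have the same ordered pair of labels.

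In the ordered case, we may assume that the child containing $u_1$ is no later than the one containing $u_2$. Then $u_1v_2$ is an edge, a contradiction. In the constant case, $u_s$ and $v_t$ must lie in the same child whenever $s\ne t$. Then $u_1,v_2,u_3,v_1$ all lie in one child, again a contradiction.

So the path splits into at most $6p^2+1$ subpaths, each inside one child. Induction on the height gives the bound. ∎

*Proof of Proposition 5.1.* We build the model from the leaves upwards. An exceptional slot adds one to the height. We show that a short segment $J$ adds at most two, which gives height at most $3N$.

Let $x$ and $Y$ be as in Lemma 5.3. *Link* two vertices of $x$ if they are $w_J$-anomalous, or if their labels have weight $1$. Between different components of the link graph, vertices labelled $i$ and $j$ have adjacency $w_J(i,j)/2$. So we may take these components as the children of a new root.

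Fix a component $K$. Call two label pairs of weight $1$ *parallel* if their orders on $Y$ are equal or opposite. This is an equivalence relation, and $(i,j)$ is parallel to $(j,i)$.

Suppose that $w_J(i,j)=w_J(i',j')=1$, and that an anomalous path in $x$ joins a vertex labelled $i$ to a vertex labelled $i'$. By Lemma 5.3 the path lies in a single $y\in Y$. By Lemma 5.4 we may take it to have at most $b-2$ vertices. Adding vertices of $y$ labelled $j$ and $j'$ gives a graph that occurs in $J^+$. By coherence, $(i,j)$ and $(i',j')$ are parallel.

Every path in the link graph alternates between anomalous paths and steps of weight $1$. Hence all pairs of weight $1$ among the labels of $K$ are parallel. Order $Y$ by one of their orders, or arbitrarily if there is none. For $y<y'$, the adjacency between $K\cap y$ and $K\cap y'$ now depends only on labels. We take the nonempty sets $K\cap y$ as the children of $K$, each with the model inherited from $y$. ∎

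### 5.4. The main theorems

**Theorem 5.5.** *For a hereditary class $\mathscr C$, the following are equivalent:*

1. *$\mathscr C$ has quasi-low linear rankwidth covers;*
2. *$\mathscr C$ is monadically NIP, and whenever it contains all powers of a seed, these have bounded linear rankwidth;*
3. *$\mathscr C$ is monadically NIP, and no wild seed has all its powers in $\mathscr C$;*
4. *for every $p$ there is $h$ such that the graphs of $\mathscr C$ have $p$-covers of size $n^{o(1)}$ by sets with ordered models of height at most $h$ and $p$ labels.*

*Proof.* (1)⇒(2). For dependence we use a counting argument, as [2] does for colorings. Suppose that $\mathscr C$ contains the graphs $G_t$ of Theorem 2.3, and let $r$ be the width bound for $p=q$. Choose $t'$ with $\operatorname{lrw}(G_{t'})>r$. Some set in the cover of $G_t$ contains $t^{2-o(1)}$ of the sets $C_{ij}$. By the Kővári–Sós–Turán theorem, for large $t$ their indices include a product $A\times B$ with $|A|=|B|=t'$. This is a contradiction.

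Now suppose that $\mathscr C$ contains all powers of a seed $(\theta,Z)$ with $m$ points. Let $r$ be the width bound for $p=|Z|$. Some set in the cover of $\theta^d\bullet Z$ contains $m^{d-o(d)}$ of the copies of $Z$. For each fixed $e$ and large $d$, Lemma 3.2 shows that this set contains $\theta^e\bullet Z$. So all powers have linear rankwidth at most $r$.

(2)⇒(3) follows from Lemma 3.1, since ramified classes have unbounded linear rankwidth.

(3)⇒(4). Apply Proposition 5.1 repeatedly to the tuples not yet covered. For large $n$, this covers all tuples with at most $pn^\varepsilon\ln n+1$ sets. For small $n$, use all sets of at most $p$ vertices. The height $h$ does not depend on $\varepsilon$.

(4)⇒(1) is Lemma 2.1. ∎

**Theorem 5.6.** *The six conditions listed in the introduction are equivalent.*

*Proof.* (1)⇒(2). The hereditary closure of a transduction of $\mathscr C$ is again a transduction of $\mathscr C$, so it is not ramified. It is therefore monadically NIP, and by Lemma 3.1 it satisfies condition 3 of Theorem 5.5.

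(2)⇒(3) follows from (F1), and (3)⇒(4) holds because cographs are perfect. For (4)⇒(5), use $n\le\chi\alpha\le n^{o(1)}\omega\alpha$. The implication (5)⇒(6) is immediate.

(6)⇒(1). By Erdős's bound on Ramsey numbers, there is a graph $F$ with $\max(\alpha(F),\omega(F))<|F|^{\delta}$. Both $\alpha$ and $\omega$ are multiplicative under lexicographic products, so all powers $F^{\bullet d}$ satisfy the same inequality. By (F2) these powers have bounded rankwidth, so every ramified class transduces them. ∎

For $p=1$ the hypothesis becomes particularly simple.

**Corollary 5.7.** *Let $\mathscr C$ be a hereditary monadically NIP class that does not contain all cographs. Then its graphs can be partitioned into $n^{o(1)}$ cographs with cotrees of bounded height. In particular, they satisfy $\chi\le n^{o(1)}\omega$.*

*Proof.* With one label, all weights are even, so a wild seed has type (a). Its template is a graph with an edge and a non-edge, so its powers contain all cographs. Apply Proposition 5.1 with $p=1$ repeatedly, as above. ∎

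**Remark 5.8.** Condition 2 of Theorem 5.6 must refer to all transductions, because trivially perfect graphs have quasi-low linear rankwidth covers. To see this, take a heavy path decomposition of the underlying forest, and color each vertex by the number of light edges above it. This uses at most $\log_2n+1$ colors. Order the vertices by a depth-first search that visits heavy children last. At any cut, the earlier vertices with a later neighbor are ancestors of the next vertex, and those of one color have the same later neighbors. So any $p$ colors induce linear rankwidth at most $p$.

## 6. Covers of constant size

### 6.1. Witnesses in linear orders

We use Simon's factorization forest theorem [18]. Fix a morphism from words to a finite monoid. Then every nonempty word has a factorization tree of bounded depth in which the children of any node with at least three children all map to the same idempotent.

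**Lemma 6.1.** *For every formula $\varphi(x_1,\dots,x_k,y)$ on colored linear orders, with $k\ge1$, there is $M$ with the following property. Every finite colored linear order has a map $F$ from positions to sets of at most $M$ positions such that, whenever $\exists y\,\varphi(\bar a,y)$ holds, some witness lies in $F(a_1)\cup\dots\cup F(a_k)$.*

*Proof.* View the order as a word. Let $g$ map each word to its first-order type of the quantifier rank of $\varphi$. These types form a finite monoid. Take a factorization tree for $g$.

We put $a$ in $F(a)$, and we add to every $F(a)$ the sets constructed for the first and last positions. We may then treat these two positions as parameters, and assume that the witness $y$ lies strictly between consecutive parameters $a<a'$. By composition of types, the truth of $\varphi$ depends on $y$ only through
$$\bigl(g(\text{word between }a\text{ and }y),\ \text{letter at }y,\ g(\text{word between }y\text{ and }a')\bigr).\tag{$*$}$$

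The *profile* of a position in a node consists of its letter and the types of the parts of the node before and after it. For each ancestor $u$ of $a$, including the leaf $a$, add the following to $F(a)$:

* among the positions $y>a$ of $u$, one for each combination of the type between $a$ and $y$, the letter at $y$, and the type of the rest of $u$; symmetrically for $y<a$;
* for each profile, one position with this profile in the sibling just before $u$;
* for each profile, one position with this profile in each of the first two later siblings of $u$ that have one.

Positions that do not exist are skipped. The size of $F(a)$ is bounded.

Let $u,u'$ be the children of the least common ancestor of $a,a'$ that contain them. If $y\in u\cup u'$, the first item provides a position with the same triple $(*)$. Otherwise $y$ lies in a child $c$ between them, and all children have the same idempotent type.

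If $c$ is just before $u'$, or is one of the first two siblings after $u$ having the profile of $y$, use the selected position in $c$. If not, let $c'$ be the second of those two siblings. Both $c$ and $c'$ are separated from $u$ and from $u'$ by at least one child. By idempotence, the position selected in $c'$ has the same triple $(*)$ as $y$. ∎

### 6.2. Closure under transductions

**Theorem 6.2.** *Every transduction of a class with low linear rankwidth covers has low linear rankwidth covers.*

*Proof.* Call a class of relational structures *linearly coverable* if, for every $p$, it has $p$-covers of bounded size whose induced substructures form a transduction of linear orders. For graphs, this means having low linear rankwidth covers.

The property is preserved by adding unary predicates, by adding quantifier-free definable relations, by forgetting relations, and by taking induced substructures. We argue by induction on formulas, using dummy variables to keep at least one variable free. It then suffices to show that we may add a relation $R'(\bar x)=\exists y\,R(\bar x,y)$, where $R$ is in the signature and $k=|\bar x|\ge1$.

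Take a $(k+1)$-cover of bounded size of a structure $\mathbf A$. On each of its sets, $R$ is defined by a fixed formula in a colored linear order. Apply Lemma 6.1 to each of these orders. Let $F(v)$ consist of $v$ and all elements of $\mathbf A$ selected for $v$. Then $|F(v)|\le M'$ for a constant $M'$. A tuple $\bar a\in R'$ lies in one set of the cover together with some witness. So it has a witness in $F(a_1)\cup\dots\cup F(a_k)$.

Given $p$, take a $pM'$-cover of bounded size, as in the definition. For each of its sets $U$, put
$$U^\circ=\{v:F(v)\subseteq U\}.$$
These sets form a $p$-cover. For $\bar a$ in $U^\circ$, the relation $R'(\bar a)$ holds exactly when $\mathbf A[U]\models\exists y\,R(\bar a,y)$. Hence $(\mathbf A,R')[U^\circ]$ is obtained from $\mathbf A[U]$ by a fixed transduction. ∎

By (F1) and (F3), it follows that classes with low linear rankwidth covers are not ramified, and that all their transductions are linearly $\chi$-bounded. Linearity is essential in Theorem 6.2.

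**Proposition 6.3.** *Low rankwidth covers are not preserved by transductions.*

*Proof.* Let $F$ be a square grid, and take the complete $|F|$-ary tree of depth $d$. Form $G_{F,d}$ by joining every node to all its descendants, and placing a copy of $F$ on the children of every inner node.

Color the non-root nodes by their two grid coordinates modulo $p+1$, and color the root arbitrarily. In each grid, any $p$ colors induce components with at most $p^2$ vertices. The strict descendants of any node form a module. Hence any $p$ colors induce a graph in the substitution closure of the graphs with at most $2p^2$ vertices. By (F2), the graphs $G_{F,d}$ have low rankwidth covers.

Now mark the leaves. A node is above a leaf if it equals that leaf or is an inner node adjacent to it. Join two leaves $\ell,\ell'$ if there are adjacent nodes $u,u'$ such that $u$ is above $\ell$ but not $\ell'$, and $u'$ is above $\ell'$ but not $\ell$. This transduction produces $F^{\bullet d}$. Grids have unbounded rankwidth. So by (F3), these graphs do not even have $1$-covers of bounded size and bounded rankwidth. ∎

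## 7. Conclusion and open problems

The classes that do not transduce tree orders form the largest transduction-closed family with quasi-low linear rankwidth covers. This family contains the monadically stable classes and the classes with low linear rankwidth covers. On its side of the line, the Erdős–Hajnal exponent is at least $1/2-o(1)$ in every transduction. On the other side, transductions make it arbitrarily small.

For constant size, covers and colorings are interchangeable. For size $n^{o(1)}$ the usual conversion is too expensive, and our proof gives a coloring only for $p=1$.

**Problem 7.1.** Does every non-ramified class have colorings with $n^{o(1)}$ colors in which any $p$ colors induce bounded linear rankwidth?

Theorem 5.5 describes quasi-low covers by induced subgraphs. By Remark 5.8, the dividing line itself needs further obstructions.

**Problem 7.2.** Characterize the hereditary non-ramified classes by forbidden induced subgraphs.
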